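\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1:}}
\renewcommand{\proofname}{\normalfont\bfseries Proof}

\begin{document}

\begin{center}
{\LARGE\bf Classification of compact $SL(2,\HH)$-manifolds\\[2mm]
and their HKT metrics}
\end{center}
\begin{center}
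Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Grantcharov, Lejmi and Verbitsky characterized the HKT manifolds among compact hypercomplex manifolds with Obata holonomy in $SL(2,\HH)$ by the parity of $h^{0,1}$. We classify all compact manifolds with holonomy in $SL(2,\HH)$, HKT or not. Each is hyperk\"ahler, or is finitely covered by a two-step nilmanifold or by a principal torus bundle over a hyperk\"ahler orbifold. In particular, $SL(2,\HH)$ itself is not the holonomy group of a compact hypercomplex manifold. When $h^{0,1}$ is even we construct a balanced HKT metric. We then solve the quaternionic Monge--Amp\`ere equation on all these manifolds, which proves the Alesker--Verbitsky conjecture in real dimension 8.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{$SL(n,\HH)$-manifolds: definition and examples}

A {\bf hypercomplex manifold} $(M,I,J,K)$ carries three complex structures with $IJ=-JI=K$. They are parallel for a unique torsion-free connection $\nabla$, the {\bf Obata connection}. If its holonomy lies in $SL(n,\HH)$, where $4n=\dim_\R M$, we call $M$ an {\bf $SL(n,\HH)$-manifold}. All manifolds are assumed connected. Hodge types refer to $I$, and $h^{0,1}=\dim H^1(M,\mathcal O_{(M,I)})$.

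A quaternionic Hermitian metric is encoded by a $(2,0)$-form $\Omega$. The metric is {\bf HKT} if $\pa\Omega=0$, and {\bf balanced} if its K\"ahler forms are coclosed.

Hyperk\"ahler manifolds are $SL(n,\HH)$-manifolds, and so are nilmanifolds with a left-invariant hypercomplex structure \cite{BDV}. In real dimension 8 the latter were studied by Dotti and Fino \cite{DF}, and some of them have no HKT metric \cite{FG}. Further examples come from the constructions of Joyce and Swann \cite{Jo,Sw}, which we need in the following form.

\begin{definition}\label{twist}
Let $S$ be a compact hyperk\"ahler orbifold of real dimension 4, with K\"ahler forms $\omega_I,\omega_J,\omega_K$. Let $T$ be the quotient of $\HH$ by a lattice, and let $M\to S$ be a principal $T$-orbibundle with smooth total space. Suppose that $M$ has a connection with curvature
\begin{equation}\label{curv}
\Theta=\omega_I\otimes Iv+\omega_J\otimes Jv+\omega_K\otimes Kv+\Theta^-,
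\end{equation}
where $v\in\HH$ is constant and $\Theta^-$ is anti-self-dual. Define $I,J,K$ on the horizontal spaces by lifting from $S$, and on the vertical spaces by identifying them with $\HH$. We call $M$ a {\bf torus twist}.
\end{definition}

Torus twists are $SL(2,\HH)$-manifolds (Example \ref{extwist}).

\subsection{Main results: classification and existence of metrics}

Grantcharov, Lejmi and Verbitsky \cite{GLV} gave the following criterion: a compact $SL(2,\HH)$-manifold is HKT if and only if $h^{0,1}$ is even. Lejmi and Weber \cite{LW} gave a related criterion in terms of quaternionic Bott--Chern cohomology. These results do not say which manifolds occur. Our main theorem does, in analogy with Boyer's classification in real dimension 4 \cite{Bo}.

\begin{theorem}\label{main}
A compact hypercomplex manifold $M$ of real dimension 8 has Obata holonomy in $SL(2,\HH)$ if and only if one of the following holds:
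\begin{description}
\item[(i)] $M$ admits a compatible hyperk\"ahler metric;
\item[(ii)] a finite cover of $M$ is a two-step nilmanifold with a left-invariant hypercomplex structure;
\item[(iii)] a finite cover of $M$ is a torus twist.
\end{description}
\end{theorem}

\noindent{\bf Proof:} Subsection \ref{subclass} and Example \ref{extwist}. \qed

\medskip
The group $GL(2,\HH)$ is the holonomy group of a compact hypercomplex manifold, namely $SU(3)$ \cite{So}. For $SL(2,\HH)$ the situation is different.

\begin{corollary}\label{hol}
No compact hypercomplex manifold has Obata holonomy equal to $SL(2,\HH)$. The Obata connection of a compact $SL(2,\HH)$-manifold is geodesically complete.
\end{corollary}

\noindent{\bf Proof:} Remark \ref{complete}. \qed

\medskip
The same analysis strengthens the parity criterion.

\begin{theorem}\label{parity}
For a compact $SL(2,\HH)$-manifold $M$ the following are equivalent: (i) $h^{0,1}$ is even; (ii) $M$ admits an HKT metric; (iii) $M$ admits a balanced HKT metric.
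\end{theorem}

\noindent{\bf Proof:} Subsection \ref{subparity}. \qed

\medskip
Alesker and Verbitsky \cite{AV} conjectured that the quaternionic Monge--Amp\`ere equation is smoothly solvable on every compact HKT manifold with holomorphically trivial canonical bundle. Dinew and Sroka \cite{DS} proved this for hyperk\"ahler manifolds. Gentili and Vezzoni \cite{GV1} treated 8-dimensional nilmanifolds with data invariant under a 3-torus. Recently Gentili, Trusiani and Vezzoni \cite{GTV} obtained continuous solutions in the locally flat case.

\begin{theorem}\label{MA}
Let $M$ be a compact $SL(2,\HH)$-manifold, $\Omega$ the $(2,0)$-form of any quaternionic Hermitian metric, and $f\in C^\infty(M,\R)$. Then there are a unique $A\in\R$ and a smooth real function $\varphi$, unique up to a constant, such that
\[
(\Omega+\pa\pa_J\varphi)^2=e^{f+A}\,\Omega^2,\qquad \Omega+\pa\pa_J\varphi>0 .
\]
\end{theorem}

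\noindent{\bf Proof:} Section \ref{secMA}. \qed

\medskip
A compact HKT manifold with trivial canonical bundle is an $SL(n,\HH)$-manifold \cite{V1}. So Theorem \ref{MA} contains the Alesker--Verbitsky conjecture in real dimension 8. We make no claim in higher dimensions.

\begin{remark}
The proof in \cite{GLV} (we refer to the version of September 2014) uses a current which annihilates the real $\pa$-closed $(2,0)$-forms, and infers that it annihilates all $\pa$-exact forms. We were unable to justify this step, because the real part of a $\pa$-exact form need not be $\pa$-closed. Our proof of Theorem \ref{parity} does not rely on the results of \cite{GLV}.
\end{remark}

\subsection{Harmonic sections and the Siu--Sampson argument}

At each point, the quaternionic Hermitian metrics of unit volume form the space $SL(2,\HH)/Sp(2)$, which is the real hyperbolic 5-space. This coincidence is the basis of the proof.

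\medskip\noindent{\bf Scheme of the proof:}
\step1 We look for a harmonic section of this bundle of hyperbolic spaces, following Donaldson, Corlette and Jost--Yau \cite{Do,Co,JY}. A version of the Siu--Sampson formula \cite{Si,Sa}, combined with the vanishing of torsion, shows that such a section is a hyperk\"ahler metric. If there is none, we obtain a parallel quaternionic line subbundle $F\subset TM$.
\step2 The foliation $F$ is Riemannian. Convexity of a principal eigenvalue, together with the same integral formulas, shows that it is transversally hyperk\"ahler and has an invariant complement.
\step3 The curvature of this complement has the form \eqref{curv}, and $v$ determines the parity of $h^{0,1}$. Molino's theory shows that $F$ is transversally flat or has compact leaves.
\step4 The splitting of $TM$ gives the second order estimate for the Monge--Amp\`ere equation, first along $F$ and then across it.

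\section{$SL(2,\HH)$-manifolds: basic notions}

From now on $M$ is a compact $SL(2,\HH)$-manifold, and $\Phi$ is a parallel, real, positive $(4,0)$-form. For a $(4,0)$-form $\alpha$ we abbreviate $\int_M\alpha\wedge\bar\Phi$ to $\int\alpha$. This integral vanishes on the images of $\pa$ and of $\pa_J=J^{-1}\bar\pa J$.

\subsection{The Lorentzian bundle of real $(2,0)$-forms}

For a real 1-form $a$, put $a'=a^{1,0}$ and $a''=J^{-1}a^{0,1}$. A $(2,0)$-form $\chi$ is {\bf real} if $J\bar\chi=\chi$. Real $(2,0)$-forms constitute a bundle $V$ of rank 6, spanned by the forms $a'\wedge a''$. We identify $V$ with the bundle of quaternionic Hermitian forms on $TM$ by
\[
a'\wedge a''\ \longleftrightarrow\ a^2+(Ia)^2+(Ja)^2+(Ka)^2,
\]
and use the same letter for both objects. Positivity refers to the Hermitian form. Define a parallel scalar product on $V$ by
\[
\chi\wedge\xi=-\la\chi,\xi\ra\,\Phi .
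\]
Up to a constant, $\chi\wedge\chi$ is the determinant $\chi_{11}\chi_{22}-|\chi_{12}|^2$ of a quaternionic Hermitian matrix. Thus $\la\,,\ra$ has signature $(5,1)$, and the metrics fill one half of the timelike cone. A nonzero semipositive null vector $\sigma$ has a quaternionic line $\ker\sigma$ as its kernel. Moreover $\sigma\wedge a'\wedge a''\ge0$, with equality exactly when $a$ vanishes on $\ker\sigma$.

For a metric $g$ put $\tr_g\chi=2\,(\chi\wedge g)/(g\wedge g)$, so that $\tr_g(a'\wedge a'')=|a|^2$. The signature gives the following pointwise Hodge index inequality.

\begin{lemma}\label{index}
Let $B$ be a real $(2,0)$-form with values in a Euclidean vector bundle, and suppose $\tr_gB=0$. Then $\la B\wedge B\ra\le0$, with equality only where $B=0$. \qed
\end{lemma}

\subsection{Curvature and two integral formulas}

The curvature $R$ of $\nabla$ commutes with $I,J,K$ and is of type $(1,1)$ for each of them (see \cite{So}). The next lemma holds on any hypercomplex manifold.

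\begin{lemma}\label{line}
Let $e_1,\dots,e_4$ denote the vectors $e,Ie,Je,Ke$. Then $\sum_iR(X,e_i)e_i=0$ for all $X$.
\end{lemma}

\begin{proof}
Put $P(X)=R(X,e)e$ and $Q=P-IPI$. The sum equals
\[
(P-IPI-JPJ-KPK)X=(Q-JQJ)X.
\]
The Bianchi identity for $X,e,Ie$ gives $IP+PI=-R(e,Ie)$. Hence $Q=IR(e,Ie)$ anticommutes with $J$, and $JQJ=Q$.
\end{proof}

Let $E$ be a real vector bundle with a connection whose curvature is of type $(1,1)$ for $I,J,K$. Examples are $V$ and its parallel subquotients. The operators $\pa,\pa_J$ extend to operators $D',D''$ on $E$-valued $(p,0)$-forms, and
\[
D'^2=D''^2=D'D''+D''D'=0 .
\]
For a section $s$ of $E$ and a local coframe $e^i$ we have
\[
D'D''s=\sum (e^i)'\wedge(e^j)''\otimes\nabla^2_{ij}s.
\]
The curvature does not contribute to this sum, so $D'D''s$ is real. Its trace is the elliptic operator
\[
Ls:=\tr_gD'D''s=\sum g^{ij}\nabla^2_{ij}s .
\]
For a 1-form $a$ we also write $\dv a=\sum g^{ij}\nabla_ia_j$. Unless stated otherwise, $TM$ carries the Obata connection in these formulas.

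For $E=V$, the exterior product defines a map $m:\Lambda^{p,0}\otimes V\to\Lambda^{p+2,0}$.

\begin{lemma}\label{two}
For every section $s$ of $V$,
\[
\int\la D'D''s\wedge D'D''s\ra=0\qquad\text{and}\qquad\int m(D'D''s)=0 .
\]
\end{lemma}

\begin{proof}
The first integrand is $\pa\la D''s\wedge D'D''s\ra$. Since $\nabla$ is torsion-free, $\pa=\sum(e^i)'\wedge\nabla_i$ and $\pa_J=\sum(e^i)''\wedge\nabla_i$ on $(p,0)$-forms. So the second integrand is $\pa\pa_Js$.
\end{proof}

\section{Harmonic sections and reduction of holonomy}

Fix a quaternionic Hermitian metric $g$. A {\bf unit section} is a positive section $u$ of $V$ with $\la u,u\ra=-1$. Its derivative $\nabla u$ takes values in the Euclidean bundle $u^\perp$. We call $u$ {\bf harmonic} if $Lu=|\nabla u|^2u$.

\subsection{Harmonic sections are hyperk\"ahler metrics}

\begin{proposition}\label{rigid}
A harmonic unit section is parallel, hence is a hyperk\"ahler metric.
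\end{proposition}

\begin{proof}
Put $e=\la D'u\wedge D''u\ra$. This form is semipositive, and $\tr_ge=|\nabla u|^2$. Differentiating $\la D''u,u\ra=0$ gives $D'D''u=H+e\otimes u$, where $H$ has values in $u^\perp$. Harmonicity means $\tr_gH=0$. By Lemma \ref{two},
\[
\int\la H\wedge H\ra=\int e\wedge e\ge0 ,
\]
so $H=0$ by Lemma \ref{index}. The second formula of Lemma \ref{two} now reads $\int e\wedge u=0$. Hence $e=0$.
\end{proof}

\subsection{Existence of harmonic sections}

By the maximum principle and the Fredholm alternative, there is a positive density $\nu$ such that $L(C^\infty(M))=\{h:\int_Mh\,\nu=0\}$. Let $\ell\subset V$ be a parallel null line subbundle. Choose a nowhere vanishing semipositive section $\sigma$ of $\ell$, write $\nabla\sigma=\eta\otimes\sigma$, and put
\[
\deg\ell=\int_M(\dv\eta)\,\nu .
\]
This number does not depend on $\sigma$.

\begin{proposition}\label{dich}
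Either there is a harmonic unit section, or $V$ has a parallel null line subbundle $\ell$ with $\deg\ell\ge0$.
\end{proposition}

\begin{proof}
We use a perturbed equation, in the manner of Uhlenbeck and Yau \cite{UY}. Fix a unit section $u_0$. For a unit section $u$ put $f=-\la u,u_0\ra\ge1$. For $0<\varepsilon\le1$ consider
\begin{equation}\label{pert}
Lu=|\nabla u|^2u+\varepsilon(fu-u_0).
\end{equation}

\step1 Put $n=u/f$, $b=\la n,\nabla u_0\ra$, $\zeta=\nabla n-b\,n$ and $p=b+d\log f$. Then $n-u_0$ lies in the unit ball of $u_0^\perp$, so $n$ and $b$ are bounded independently of $u$. Also $\zeta$ has values in $u_0^\perp$, and $\nabla u=f(\zeta+pn)$. Since $\la\nabla u,n\ra=0$ and $\la n,n\ra=-f^{-2}$, we get $\la\zeta,n\ra=f^{-2}p$. Therefore $|\nabla u|^2=f^2|\zeta|^2+|p|^2$.

A solution of \eqref{pert} satisfies
\begin{equation}\label{Lf}
Lf=f|\nabla u|^2+\varepsilon(f^2-1)-2\la\nabla u,\nabla u_0\ra-\la u,Lu_0\ra .
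\end{equation}
In $L\log f=Lf/f-|p-b|^2$ all terms containing $p$ cancel, leaving
\begin{equation}\label{Llog}
L\log f=f^2|\zeta|^2-2\la\zeta,\nabla u_0\ra-|b|^2-\la n,Lu_0\ra+\varepsilon(f-f^{-1}).
\end{equation}
In particular $L\log f\ge\frac12f^2|\zeta|^2-C+\varepsilon(f-f^{-1})$. By the maximum principle, $f\le1+C/\varepsilon$.

\step2 A bound on $f$ implies bounds on all derivatives of $u$, uniformly in $\varepsilon$. Indeed, if $f$ is bounded, \eqref{Lf} gives $Lf\ge\frac12|\nabla u|^2-C$. Bochner's formula, with the Levi-Civita connection on $TM$, gives
\[
\tfrac12L|\nabla u|^2=\la\nabla^2u,\nabla^2u\ra+\la\nabla Lu,\nabla u\ra+O(1+|\nabla u|^2).
\]
The first term is at least $-|\nabla u|^4$, and the second is $|\nabla u|^4+O(1+|\nabla u|^2)$. The maximum principle for $|\nabla u|^2+C'f$, with $C'$ large, bounds $|\nabla u|$. Elliptic regularity then bounds the higher derivatives.

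\step3 Equation \eqref{pert} is solvable for every $\varepsilon$. To see this, join $\nabla$ linearly to a metric connection on $V$ for which $u_0$ is parallel. At that end of the path, $u_0$ is a solution. Steps 1 and 2 use only that the connection is metric, so they hold uniformly along the path. The linearized operator acts on sections $w$ of $u^\perp$ by
\[
w\mapsto L^\perp w-\Big(|\nabla u|^2w-\sum g^{ij}\la w,\nabla_iu\ra\nabla_ju\Big)-\varepsilon fw,
\]
where $L^\perp$ is formed with the induced connection on $u^\perp$. It has index zero. Its zeroth order term is negative definite, so it is injective by the maximum principle for $|w|^2$. The continuity method applies.

\step4 Let $\varepsilon\to0$. If $\sup f$ stays bounded along a sequence, Step 2 yields a harmonic section. Suppose instead that $\sup f\to\infty$. The inequality $L\log f\ge-C$ and the Green function of $L$ bound $\sup\log f-\log f$ in $L^1$. Hence $f\to\infty$ in measure.

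Integrating \eqref{Llog} against $\nu$ bounds $f\zeta$ in $L^2$. So $n$ is bounded in $W^{1,2}$, and $\|\zeta\|_{L^1}\le\|f\zeta\|_{L^2}\|f^{-1}\|_{L^2}\to0$. A subsequence of the sections $n$ converges in $L^2$ to a bounded section $\sigma$ with
\[
\la\sigma,\sigma\ra=0,\qquad\la\sigma,u_0\ra=-1,\qquad\nabla\sigma=\eta\otimes\sigma,\quad\eta=\la\sigma,\nabla u_0\ra .
\]
By the last equation $\sigma$ is smooth, and it spans a parallel null line bundle $\ell$. We have $\dv\eta=|\eta|^2+\la\sigma,Lu_0\ra$, and \eqref{Llog} gives
\[
\int_M\big(|b|^2+\la n,Lu_0\ra\big)\nu\ge-2\int_M\la\zeta,\nabla u_0\ra\,\nu\longrightarrow0 .
\]
Thus $\deg\ell\ge0$.
\end{proof}

\section{The parallel foliation}

In this section we assume that $V$ has a parallel null line subbundle $\ell$ with $\deg\ell\ge0$. We use $\sigma$ and $\eta$ as above, and put $c=\pa\eta''$. Then
\begin{equation}\label{DDs}
D'D''\sigma=(c+\eta'\wedge\eta'')\otimes\sigma .
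\end{equation}
So $c$ is real, and $\tr_gc=\dv\eta$.

The subbundle $F=\ker\sigma\subset TM$ is parallel, hence integrable. The structures $I,J,K$ descend to the local leaf spaces. The Hessian of the projection to a local leaf space is symmetric and $\HH$-bilinear, hence zero. So the projection respects the Obata connections. A tensor is called {\bf basic} if it is locally pulled back from a leaf space.

\subsection{The foliation is Riemannian}

\begin{lemma}\label{riem}
One can choose $\sigma$ so that $\sigma$ and $\eta$ are basic.
\end{lemma}

\begin{proof}
Put $t=0$ if $\deg\ell=0$, and $t=1$ otherwise. We solve
\[
Lh+\dv\eta=te^h\tr_g\sigma .
\]
Choose $h_0$ such that $Lh_0+\dv\eta$ is constant; this constant has the sign of $\deg\ell$. If $t=0$, take $h=h_0$. If $t=1$, then $h_0-C$ and $h_0+C$ are a subsolution and a supersolution for large $C$, so a solution exists.

After replacing $\sigma$ by $e^h\sigma$, we have $\tr_g(c-t\sigma)=0$. Now $\int c\wedge c=0$ because $c$ is $\pa$-exact, and $\sigma\wedge\sigma=0$. By Lemma \ref{two} and \eqref{DDs},
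\begin{equation}\label{ceta}
\int c\wedge\sigma=-\int\eta'\wedge\eta''\wedge\sigma\le0 .
\end{equation}
Therefore $\int(c-t\sigma)^2\ge0$, and $c=t\sigma$ by Lemma \ref{index}. The left side of \eqref{ceta} is then zero, so $\eta|_F=0$. Thus $\sigma$ is parallel along $F$, which makes it basic. Then $\eta$ is basic as well.
\end{proof}

So $F$ is a Riemannian foliation with transverse metric $\sigma$. A {\bf splitting} is a null section $\tau$ of $V$ with $\sigma\wedge\tau=\Phi$. Equivalently, it is a quaternionic complement $N=\ker\tau$ to $F$. Each splitting gives a bundle-like metric $\sigma+\tau$. From now on $g$ denotes such a metric; note that $\tr_g\sigma=1$. On basic functions and basic 1-forms, $L$ and $\dv$ agree with the corresponding operators of the local leaf spaces.

\subsection{Principal eigenvalues on basic functions}

We use the following result of \'Alvarez L\'opez \cite{AL}. For a bundle-like metric on a compact manifold, the $L^2$-orthogonal projection onto basic forms sends smooth forms to smooth basic forms, and the projection of the mean curvature form of the leaves is closed.

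Write $(\,,)$ for the metric on 1-forms. Since $\nabla\sigma=\eta\otimes\sigma$, the Riemannian divergence of a 1-form $a$ on a local leaf space is $\dv a+(\eta,a)$. The divergence theorem on $M$ therefore provides a \emph{closed} basic 1-form $\kappa$ such that
\begin{equation}\label{stokes}
\int_M\big(\dv a+(\eta+\kappa,a)\big)\,d{\rm vol}_g=0\qquad\text{for all basic }a .
\end{equation}

For a basic 1-form $a$, define
\[
L_ah=Lh+2(a,dh)+(\dv a+|a|^2)h .
\]
For large $C$, the inverse of $C-L_a$ preserves smooth basic functions. Indeed, the Lax--Milgram theorem solves $(C-L_a)h=k$ in the $W^{1,2}$-closure of these functions, against basic test functions. Projecting an arbitrary test function shows that $h$ is a weak solution on $M$, hence smooth. By the Krein--Rutman theorem, $L_a$ has a positive basic eigenfunction $h_a$. Denote its eigenvalue by $\lambda(a)$.

For positive basic $h$ we have $L_a(hk)=hL_{a+d\log h}k$. So $\lambda$ is unchanged by adding an exact basic form. Replacing $a$ by $a+d\log h_a$, we can always arrange that $\dv a+|a|^2=\lambda(a)$; we then call $a$ {\bf normalized}.

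\begin{lemma}\label{eig}
\begin{description}
\item[(i)] $\lambda(0)=0$ and $\lambda(a)=\lambda(\eta+\kappa-a)$.
\item[(ii)] $\lambda$ is convex, and strictly convex along any line whose direction is not exact.
\item[(iii)] If $\beta$ is a closed, non-exact basic form with $\lambda(\beta)=0$, then $\lambda(\beta+\frac12\eta)\ge0$.
\end{description}
\end{lemma}

\begin{proof}
(i) Put $a^*=\eta+\kappa-a$. For basic $h,k$, formula \eqref{stokes} gives
\[
\int_MkL_ah=-\int_M(dk+ka^*,\,dh+ha)=\int_MhL_{a^*}k .
\]
Take $h=h_a$ and $k=h_{a^*}$.

(ii) Let $a_0,a_1$ be normalized, and let $a=(1-t)a_0+ta_1$. Then
\[
L_a1=(1-t)\lambda(a_0)+t\lambda(a_1)-t(1-t)|a_1-a_0|^2 .
\]
Integrate this against $h_{a^*}$.

(iii) Normalize $\beta$; it remains closed and is not identically zero. On a local leaf space, $\beta=d\log h$ with $Lh=0$. Put $\alpha=dh$, and let $e_i$ be an orthonormal basis. Then
\[
(L\alpha)(X)=\sum_i(\nabla^2_{X,e_i}\alpha)(e_i)-\alpha\Big(\sum_iR(e_i,X)e_i\Big)=0 .
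\]
The first sum vanishes because $\nabla\alpha$ is trace-free and $\nabla$ preserves the conformal class. The second vanishes by Lemma \ref{line}.

The connection $\nabla-\frac12\eta$ on 1-forms is metric. Kato's inequality for it gives $L_{\eta/2}|\alpha|\ge(L\alpha,\alpha)/|\alpha|=0$ where $\alpha\neq0$. Since $|\alpha|=h|\beta|$, this says that $L_{\beta+\eta/2}|\beta|\ge0$ where $\beta\ne0$. Evaluating at a maximum of $|\beta|/h_{\beta+\eta/2}$ proves (iii).
\end{proof}

\begin{proposition}\label{rho}
One can choose a basic $\sigma$ such that either $\eta=0$, or $\eta'\wedge\eta''-c=\rho\,\sigma$ with $\rho>0$.
\end{proposition}

\begin{proof}
If $\eta$ is exact, rescale $\sigma$ to make it zero. Assume that $\eta$ is not exact. We claim that $\lambda(-\eta)>0$.

Write $\lambda(t,s)=\lambda(t\eta+s\kappa)$. This function is convex, and strictly convex in $t$. Suppose that $\lambda(-1,0)\le0$. By Lemma \ref{eig}(i),
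\[
\lambda(2,1)\le0,\qquad\lambda(1,1)=\lambda(0,0)=0 .
\]
Strict convexity on the line $s=1$ gives $\lambda(0,1)>0$. In particular $\kappa$ is not exact. The point $(0,\frac13)$ lies between $(-1,0)$ and $(2,1)$, so $\lambda(0,\frac13)\le0$. Hence $\lambda(0,s)=0$ for some $s\in[\frac13,1)$.

The point $(2s,s)$ lies between $(0,0)$ and $(2,1)$, so $\lambda(2s,s)\le0$. Since $0<\frac12<2s$, strict convexity gives $\lambda(\frac12,s)<0$. This contradicts Lemma \ref{eig}(iii) for $\beta=s\kappa$, and proves the claim.

Now replace $\sigma$ by $\sigma/h_{-\eta}$. Then $|\eta|^2-\dv\eta>0$. The real form $\eta'\wedge\eta''-c$ is basic, hence a multiple of $\sigma$, and its trace is positive.
\end{proof}

\subsection{An invariant splitting}

For a splitting $\tau$, the Euclidean bundle $W=\{\sigma,\tau\}^\perp$ consists of the Hermitian forms which vanish on $F\times F$ and on $N\times N$. It is isomorphic to $\ell^\perp/\ell$, so it has a metric connection $D$ independent of $\tau$. For some $W$-valued 1-form $\psi$ we have
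\begin{equation}\label{conn}
\nabla\tau=-\eta\otimes\tau+\psi,\qquad\nabla w=Dw+\la\psi,w\ra\otimes\sigma\quad(w\in W).
\end{equation}

\begin{theorem}\label{split}
One can choose $\sigma$, $\tau$ and a $D$-parallel section $w_0$ of $W$ such that
\[
\nabla\sigma=0,\qquad\nabla\tau=\psi,\qquad\psi|_F=0,\qquad D'D''\tau=\sigma\otimes(w_0+|\psi|^2\sigma).
\]
\end{theorem}

\begin{proof}
\step1 Choose $\sigma$ as in Proposition \ref{rho}, and put $\rho=0$ in the case $\eta=0$. Fix a metric $g$ with $\tr_g\sigma=1$. From \eqref{conn},
\[
D'D''\tau=\rho\,\sigma\otimes\tau+B+e\otimes\sigma,
\]
where $e=\la\psi'\wedge\psi''\ra\ge0$, and $B=D'\psi''+\eta''\wedge\psi'$ is a real $W$-valued form computed with the connection $D$. Lemma \ref{two} becomes
\begin{equation}\label{ids}
\int\la B\wedge B\ra=2\int\rho\,\sigma\wedge e,\qquad\int\big(\rho\,\Phi+m(B)+e\wedge\sigma\big)=0 .
\end{equation}
For a section $\xi$ of $W$, the section $\tau+\xi+\frac12|\xi|^2\sigma$ is again a splitting. This change replaces $\psi$ by $\psi+D\xi+\eta\otimes\xi$, and $B$ by $B+D'D''\xi-\rho\,\sigma\otimes\xi$. So it adds $(L-\rho)\xi$ to $\tr_gB$.

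\step2 Suppose $\rho>0$. The operator $L-\rho$ on $W$ has index zero and is injective by the maximum principle. So we may assume $\tr_gB=0$. The first formula in \eqref{ids} and Lemma \ref{index} give $B=0$. Then the second formula is impossible. Hence $\eta=0$.

\step3 The operator $L$ on $W$ has index zero. Its kernel consists of the parallel sections, since $L\xi=0$ implies $L|\xi|^2=2|D\xi|^2$. No nonzero parallel section $w$ is of the form $L\xi$, because $L\la\xi,w\ra=|w|^2$ would contradict the maximum principle. So we may assume that $\tr_gB=w_0$ is parallel.

The form $B_0=B-\sigma\otimes w_0$ is trace-free. Since $\pa\sigma=0$,
\[
\int\la B_0\wedge B_0\ra=\int\la B\wedge B\ra-2\int\sigma\wedge\pa\la\psi'',w_0\ra=0 .
\]
Thus $B=\sigma\otimes w_0$, and $m(B)=\sigma\wedge w_0=0$. By \eqref{ids}, $e\wedge\sigma=0$. This means that $\psi|_F=0$ and $e=|\psi|^2\sigma$.
\end{proof}

\begin{remark}\label{complete}
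By Propositions \ref{rigid} and \ref{dich}, the holonomy of $M$ either is contained in $Sp(2)$ or preserves a quaternionic line. So it is not $SL(2,\HH)$. In the first case $\nabla$ is complete. In the second we may apply Theorem \ref{split}. Along a geodesic $\gamma$, the number $\sigma(\dot\gamma,\dot\gamma)$ is constant, and
\[
\Big|\frac d{dt}\tau(\dot\gamma,\dot\gamma)\Big|\le C\,\sigma(\dot\gamma,\dot\gamma)\,\tau(\dot\gamma,\dot\gamma)^{1/2}.
\]
So the speed grows at most linearly, and $\gamma$ is defined for all time. This proves Corollary \ref{hol}.
\end{remark}

\section{The structure of $SL(2,\HH)$-manifolds}

In this section $M$ is not hyperk\"ahler. Then Theorem \ref{split} applies, and we put $g=\sigma+\tau$. The metric $\sigma$ is hyperk\"ahler on the local leaf spaces; let $\omega_I=\sigma(I\cdot,\cdot)$, $\omega_J$, $\omega_K$ be its K\"ahler forms. The connection on $F$ preserves $\tau|_F$, so the leaves are hyperk\"ahler too.

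\subsection{The curvature of the splitting}

Let $\theta:TM\to F$ be the projection along $N$, and put $\Theta=d^\nabla\theta$. Below, $Y,Y'$ are sections of $F$, and $X,X'$ are lifts to $N$ of vector fields on a local leaf space.

\begin{proposition}\label{theta}
The bundle $F$ is flat. The components of $\Theta$ in a parallel frame of $F$ are basic 2-forms, harmonic on the local leaf spaces. Moreover, $\Theta$ has the form \eqref{curv} for a parallel section $v$ of $F$.
\end{proposition}

\begin{proof}
\step1 Since $\nabla_Y\tau=0$, the vector $\nabla_YX$ lies in $N$. It also equals $\nabla_XY-[X,Y]$, which lies in $F$. Hence
\begin{equation}\label{hor}
\nabla_YX=0,\qquad[X,Y]=\nabla_XY .
\end{equation}
So the local flow of $X$ preserves the metrics of the leaves. Also $\Theta(Y,\cdot)=0$, and $\Theta(X,X')=-\theta[X,X']$ is a Killing field along each leaf.

The leaves are Ricci-flat, so the leafwise Laplacian of $|\Theta|^2$ is twice the squared norm of the leafwise derivative of $\Theta$. As $F$ is parallel, the leafwise divergence of a section of $F$ is its divergence with respect to $\Phi\wedge\bar\Phi$. Integrating over $M$, we find that $\Theta(X,X')$ is parallel along the leaves.

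\step2 If $\Theta$ vanished identically, $g$ would be locally a product of hyperk\"ahler metrics, contrary to our assumption. So some leaf has a nonzero local parallel vector field, and is flat near that point. Ricci-flat metrics are real-analytic, and the flows of the fields $X$ are local isometries between leaves. Since $M$ is connected, all leaves are flat.

Thus $R(Y,Y')|_F=0$. Next, $R(X,Y)|_F=0$ by \eqref{hor}, because the flow of $X$ preserves the leafwise connection. Finally, \eqref{hor} and the Jacobi identity give
\[
R(X,X')Y=[[X,X'],Y]-\nabla_{[X,X']}Y=\nabla_Y\big(\Theta(X,X')\big)=0 .
\]
So $F$ is flat.

\step3 Let $Y$ be a local parallel section of $F$, and put $a=\tau(Y,\cdot)$. Then $da=\tau(Y,\Theta)$ is closed and basic. By Theorem \ref{split}, $La=w_0(Y,\cdot)$, and this 1-form is parallel by \eqref{conn}. The tensor $\nabla a=\psi(Y,\cdot)$ vanishes when either argument lies in $F$, and the trace of such tensors commutes with $\nabla$. Take an orthonormal basis $e_i$ consisting of quaternionic bases of $F$ and $N$. Commuting derivatives and using Lemma \ref{line}, we obtain
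\[
\sum_i(\nabla_{e_i}da)(e_i,\cdot)=La-d(\dv a).
\]
The right side is closed, and the left side is minus the transverse codifferential of $da$. So $da$ is annihilated by the transverse Hodge Laplacian.

\step4 Write $\Theta=\omega_I\otimes v_I+\omega_J\otimes v_J+\omega_K\otimes v_K+\Theta^-$ with $\Theta^-$ anti-self-dual. The Nijenhuis tensor of $I$ vanishes on $X,X'$ exactly when
\begin{equation}\label{nij}
\Theta(X,X')-\Theta(IX,IX')+I\Theta(IX,X')+I\Theta(X,IX')=0 .
\end{equation}
This is equivalent to $v_K=Iv_J$. Together with the conditions for $J$ and $K$, it says that $(v_I,v_J,v_K)=(Iv,Jv,Kv)$ for a section $v$ of $F$. By Step 3, the components of $v$ in a parallel frame are harmonic basic functions. Hence $L|v|^2=2|\nabla v|^2$, and $v$ is parallel by the maximum principle.
\end{proof}

\subsection{Parity of $h^{0,1}$: proof of Theorem \ref{parity}}\label{subparity}

On a hyperk\"ahler manifold all three conditions hold, because harmonic $(0,1)$-forms are parallel and form a quaternionic vector space. So we keep the assumption of this section. Step 1 adapts the degree argument of \cite{GLV}.

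\step1 The number $h^{0,1}$ is the dimension of the $\pa$-cohomology in bidegree $(1,0)$. Let $\alpha$ be a $\pa$-closed $(1,0)$-form. After adding a $\pa$-exact form, there is $t\in\C$ such that $\xi=\pa_J\alpha-t\sigma$ is trace-free.

The conjugation $\alpha\mapsto J\bar\alpha$ exchanges $\pa$ and $\pa_J$ up to sign. So $J\bar\xi=\pm\pa(J\bar\alpha)-\bar t\sigma$, and $\int\xi\wedge J\bar\xi=0$ by Stokes' theorem. Lemma \ref{index}, applied to the real and imaginary parts of $\xi$, gives $\xi=0$. If $\alpha=\pa h$ and $\pa_J\alpha=t\sigma$, then $Lh=-t$, so $h$ is constant. Therefore
\[
h^{0,1}=\dim\mathcal H,\qquad\mathcal H=\{\alpha:\ \pa\alpha=0,\ \pa_J\alpha=t(\alpha)\sigma\text{ with }t(\alpha)\in\C\}.
\]
The conjugation is a quaternionic structure on the kernel of $t$. So $h^{0,1}$ is even if and only if $t=0$.

\step2 If $\Omega$ is an HKT form, then $\pa_J\Omega=0$, and $t(\alpha)\int\sigma\wedge\Omega=\int\pa_J\alpha\wedge\Omega=0$. So $t=0$, and (ii) implies (i).

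\step3 Suppose $v\ne0$, and put $a=\tau(v,\cdot)$. Then $da=\tau(v,\Theta^-)$ is of type $(1,1)$ for $I,J,K$. So $\pa a'=0$ and $\pa_Ja'=-\pa a''$. Up to sign, $a''$ is the $(1,0)$-part of $\tau(Jv,\cdot)$. By \eqref{curv}, $\pa a''=\pm|v|^2\omega_J^{2,0}$, which is a nonzero constant multiple of $\sigma$. Thus $t\ne0$, and $h^{0,1}$ is odd.

\step4 Suppose $v=0$. Locally $\tau=a'\wedge a''$, where $a=\tau(Y,\cdot)$ for a parallel unit section $Y$ of $F$. Both $a'$ and $a''$ are constant combinations of the components of $\theta$, whose differentials are of type $(1,1)$. Hence $\pa\tau=0$, and $\Omega=\sigma+\tau$ is an HKT form. Since $\Omega^2=2\Phi$ is holomorphic, $\Omega\wedge\bar\Omega^2$ is closed, and the metric is balanced (compare \cite{V2}).

By Steps 3 and 4, (i) implies (iii). Clearly (iii) implies (ii). \qed

\subsection{Leaf closures: proof of Theorem \ref{main}}\label{subclass}

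A Riemannian foliation of a compact manifold has a locally constant sheaf of Lie algebras of transverse Killing fields, the {\bf Molino sheaf} \cite{Mo}. Its orbits on the local leaf spaces are the traces of the leaf closures. Its flows belong to the closure of the holonomy pseudogroup, so in our case they preserve $I,J,K$. By a theorem of Carri\`ere \cite{Ca}, its stalk is nilpotent if the foliation has polynomial growth. This applies to $F$, whose leaves are complete and flat.

\begin{lemma}\label{molino}
Either all leaves are compact, or the transverse metric $\sigma$ is flat.
\end{lemma}

\begin{proof}
Suppose that some leaf is not compact. Then the Molino sheaf has a nonzero center. On the universal cover $\tilde M$, this gives a nonzero $\pi_1(M)$-invariant space $\mathfrak z$ of commuting transverse Killing fields which preserve $I,J,K$.

We compute on the local leaf spaces. For $0\neq Z\in\mathfrak z$, the endomorphism $\nabla Z$ is skew and $\HH$-linear, so it is a multiple of an isometry. Hence $|d|Z|^2|^2=|Z|^2|\nabla Z|^2$. Also $L|Z|^2=2|\nabla Z|^2$, since $\sigma$ is Ricci-flat. Away from the zeros of $Z$, the function $h=\log|Z|^2$ therefore satisfies
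\begin{equation}\label{GH}
Lh=|dh|^2=|\nabla Z|^2/|Z|^2 .
\end{equation}
(This is the harmonicity of the Gibbons--Hawking potential $|Z|^{-2}$.) It suffices to show that $dh=0$. For then $Z,IZ,JZ,KZ$ are parallel, and $\sigma$ is flat.

Suppose $\dim\mathfrak z=1$. Then $dh$ descends to $M$, outside the zero set of $Z$. The zeros of $Z$ are nondegenerate, so this set consists of finitely many compact leaves, and $|dh|=O(1/r)$ at distance $r$ from it. By \eqref{hor}, $Lh$ is the divergence of the gradient of $h$ with respect to $\Phi\wedge\bar\Phi$. Integrate \eqref{GH} outside a tube of radius $r$. The boundary term is $O(r^2)$, so $dh=0$.

Suppose $\dim\mathfrak z\ge2$. For commuting $Z,Z'\in\mathfrak z$, the functions $\omega_I(Z,Z')$, $\omega_J(Z,Z')$, $\omega_K(Z,Z')$ are constant. The sum of their squares is $|Z\wedge Z'|^2$. If $Z\ne0$ had a zero, then $Z'=kZ$ on $\{Z\ne0\}$ for a real function $k$. The endomorphism $dk\otimes Z=\nabla Z'-k\nabla Z$ would be $\HH$-linear of real rank at most one, hence zero. So every $Z'$ would be a constant multiple of $Z$, a contradiction.

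Thus $|dh|^2$ is a continuous function on the compact space $(\tilde M\times\mathbb P\mathfrak z)/\pi_1(M)$. By \eqref{GH} and Bochner's formula,
\[
\tfrac12L|dh|^2=|\nabla dh|^2+(dh,\,d|dh|^2).
\]
At a maximum of $|dh|^2$ this gives $\nabla dh=0$, and then $|dh|^2=Lh=0$ there. So $dh=0$ everywhere.
\end{proof}

We now show that $M$ is as in (ii) or (iii) of Theorem \ref{main}.

\medskip\noindent{\bf The transversally flat case.} On $\tilde M$, choose parallel orthonormal quaternionic frames of $F$ and of $T\tilde M/F$. They define an orthonormal coframe $e^1,\dots,e^4,\theta^1,\dots,\theta^4$, in which $I,J,K$ have constant matrices and $de^i=0$. The coefficients of $d\theta^j$ in the basis $e^k\wedge e^l$ are harmonic basic functions, by Proposition \ref{theta}. The sum of their squares descends to $M$, so they are constant by the maximum principle.

Since $g$ is complete, $\tilde M$ is a simply connected two-step nilpotent Lie group $G$ with a left-invariant hypercomplex structure. Deck transformations act on the coframe by constant orthogonal matrices. So $\pi_1(M)$ is a cocompact discrete subgroup of the extension of $G$ by a compact group of automorphisms. By Auslander's generalization of the Bieberbach theorem \cite{Au}, $\pi_1(M)\cap G$ is a lattice in $G$ and has finite index in $\pi_1(M)$. This is case (ii).

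\medskip\noindent{\bf The case of compact leaves.} The leaf space is a compact hyperk\"ahler orbifold \cite{Mo}. Its local groups lie in $SU(2)$, so only finitely many leaves have nontrivial holonomy. An affine map of $\R^4$ with linear part in $SU(2)\setminus\{1\}$ has a fixed point. So each leaf is a torus $F_x/\Gamma_x$.

Away from the exceptional leaves, the flows of the fields $X$ are isometries between whole leaves. By \eqref{hor} their differentials are parallel transports, so the lattices $\Gamma_x$ are parallel. The exceptional leaves have codimension 4 and do not affect $\pi_1(M)$. Hence the holonomy group of the flat bundle $F$ preserves a metric and a lattice, and is finite.

On a finite cover, the parallel sections of $F$ generate a locally free action of a torus $T$. By \eqref{hor}, this action preserves $N$ and $I,J,K$. The form $\theta$ is a connection, and its curvature has the form \eqref{curv} by Proposition \ref{theta}. This is case (iii). \qed

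\section{The quaternionic Monge--Amp\`ere equation}\label{secMA}

In this section we write $\chi\cdot\xi=-\la\chi,\xi\ra$.

\subsection{A commutation formula}

\begin{lemma}\label{comm}
For every real function $\varphi$, the section $D'D''(\pa\pa_J\varphi)$ of $V\otimes V$ is symmetric.
\end{lemma}

\begin{proof}
Let $e_i$ and $f_j$ be two quadruples as in Lemma \ref{line}. We must show that $\sum_{i,j}\nabla^4\varphi(e_i,e_i,f_j,f_j)$ is symmetric in $e$ and $f$. Lemma \ref{line} gives
\[
\sum_j\nabla^3\varphi(X,f_j,f_j)=\sum_j\nabla^3\varphi(f_j,X,f_j).
\]
This identity may be differentiated, because the tensors $\sum f_j\otimes f_j$ span a parallel subbundle. So our sum equals $\sum\nabla^4\varphi(e_i,f_j,e_i,f_j)$. The sum with $e$ and $f$ exchanged equals $\sum\nabla^4\varphi(f_j,e_i,e_i,f_j)$. Their difference is
\[
-\sum_{i,j}\Big(\nabla^2\varphi\big(R(e_i,f_j)e_i,f_j\big)+\nabla^2\varphi\big(e_i,R(e_i,f_j)f_j\big)\Big),
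\]
which vanishes by Lemma \ref{line} again.
\end{proof}

\subsection{The second order estimate}

\begin{proposition}\label{C2}
Let $\chi=\Omega+\pa\pa_J\varphi>0$ satisfy $\chi\cdot\chi=2e^G$. Then $|\chi|$ is bounded in terms of $M$, $\Omega$, $\|G\|_{C^2}$ and the oscillation of $\varphi$.
\end{proposition}

\begin{proof}
Normalize $\inf\varphi=1$. Put $\Delta=\tr_\chi D'D''$. Since $\tr_\chi\xi=e^{-G}\chi\cdot\xi$, there is $c_0>0$ with
\begin{equation}\label{Dphi}
\Delta\varphi=2-\tr_\chi\Omega\le2-c_0|\chi| .
\end{equation}
Let $\|\xi\|^2$ be the sum of the squares of the two eigenvalues of $\xi\in V$ relative to $\chi$. Differentiating the equation twice gives
\[
\tr_\chi\nabla^2_{Z,Z}\chi=\nabla^2_{Z,Z}G+\|\nabla_Z\chi\|^2 .
\]
For a fixed semipositive section $s$ of $V$, we can write $s\cdot D'D''=\sum\nabla^2_{Z_i,Z_i}$ at each point, for suitable vectors $Z_i$. By Lemma \ref{comm}, $D'D''\chi$ is symmetric up to a term which depends only on $\Omega$. Therefore
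\begin{equation}\label{key}
s\cdot\Delta\chi\ge\sum_i\|\nabla_{Z_i}\chi\|^2-C|\chi| .
\end{equation}
Here we used that $|\chi|$ is bounded away from zero.

If $M$ is hyperk\"ahler, take $s$ parallel and positive. The maximum principle for $s\cdot\chi-C'\varphi$, with $C'$ large, bounds $|\chi|$. This case is known; see \cite{DS,GV2}.

Otherwise take $\sigma,\tau$ from Theorem \ref{split}. Write $\chi=x\sigma+y\tau+w$ with $w\in W$. Then
\[
x=\chi\cdot\tau,\qquad y=\chi\cdot\sigma,\qquad 2xy-|w|^2=2e^G .
\]
For $s=\sigma$ the vectors $Z_i$ form an orthonormal basis of $F$, and for $s=\tau$ they form one of $N$. Denote the corresponding sums in \eqref{key} by $T_F^2$ and $T_N^2$.

\step1 Since $\sigma$ is parallel,
\begin{equation}\label{Dy}
\Delta y\ge T_F^2-C|\chi| .
\end{equation}
At a maximum of $y-C'\varphi$, with $C'$ large, \eqref{Dphi} and \eqref{Dy} bound $|\chi|$. Hence $y\le C$ on $M$. It follows that $x$ is bounded away from zero, $|w|\le C\sqrt x$, and $|\chi|$ is comparable to $x$.

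\step2 We have
\[
\Delta x=\tau\cdot\Delta\chi+2\sum\chi^{ij}\,\nabla_i\chi\cdot\psi_j+\chi\cdot\Delta\tau .
\]
By Theorem \ref{split}, $\Delta\tau=e^{-G}y\,(w_0+|\psi|^2\sigma)$. So the last term is $O(x)$.

In the middle term only indices $j$ along $N$ occur, because $\psi|_F=0$. For such $j$, the entry $\chi^{ij}$ is $O(y)=O(1)$ if $i$ is along $N$, and $O(|w|)=O(\sqrt x)$ if $i$ is along $F$. Since $\psi_j\in W$, the product $\nabla_i\chi\cdot\psi_j$ involves only the entries of $\nabla_i\chi$ on $F\times N$. These are at most $C\sqrt{xy}\,\|\nabla_i\chi\|$. Hence
\begin{equation}\label{Dx}
\Delta x\ge T_N^2-C\sqrt x\,T_N-Cx\,T_F-Cx\ge-Cx(1+T_F).
\end{equation}

\step3 For a constant $k>\sup y$, consider
\[
Q=\log x-\tfrac12\log(k-y)-\tfrac12\log\varphi .
\]
At a maximum of $Q$ we have $dQ=0$, and so, with norms taken in the metric $\chi$,
\[
|d\log x|^2\le\frac{|dy|^2}{2(k-y)^2}+\frac{|d\varphi|^2}{2\varphi^2}.
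\]
Thus the gradient terms in $\Delta Q$ have a nonnegative sum there. By \eqref{Dphi}, \eqref{Dy} and \eqref{Dx},
\[
0\ge\Delta Q\ge-C(1+T_F)+\frac{T_F^2-C|\chi|}{2(k-y)}+\frac{c_0|\chi|-2}{2\varphi}.
\]
Fix $k$ so large that $C/(k-y)\le c_0/(2\sup\varphi)$. The terms in $T_F$ are then bounded below, so $|\chi|$ is bounded at this point. This bounds $Q$, and hence $x$, on $M$.
\end{proof}

\subsection{Proof of Theorem \ref{MA}}

We apply the continuity method to
\[
(\Omega+\pa\pa_J\varphi)^2=e^{tf+A}\Omega^2,\qquad0\le t\le1 .
\]
At $t=0$ we take $\varphi=0$ and $A=0$. The maximum principle gives $|A|\le\sup|f|$, as well as the uniqueness assertions. The linearization $(\dot\varphi,\dot A)\mapsto\Delta\dot\varphi-\dot A$ is surjective, with kernel the constant functions $\dot\varphi$. So the set of $t$ for which a solution exists is open.

On any compact quaternionic Hermitian manifold, the oscillation of a solution is bounded in terms of the metric and the supremum of the right side. This is due to Sroka \cite{Sr}; the HKT case with trivial canonical bundle is in \cite{AV}. Proposition \ref{C2} now gives $C^{-1}\Omega\le\chi\le C\Omega$.

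In $I$-holomorphic coordinates, the $I$-invariant part of $\nabla^2\varphi$ contains no Christoffel symbols. So, as a real symmetric matrix, $\chi=\Omega+\mathcal T(D^2\varphi)$, where
\[
\mathcal T(P)=P+P(I\cdot,I\cdot)+P(J\cdot,J\cdot)+P(K\cdot,K\cdot),
\]
and the equation prescribes $\log\det\chi$. We use the Evans--Krylov theorem in the form of \cite[Theorem 1.2]{TWWY}. It gives an interior $C^{2,\alpha}$ bound for bounded $C^2$ solutions of an equation $\mathcal F(\Omega+\mathcal T(D^2\varphi))=h$ with H\"older data, under two hypotheses. First, the argument of $\mathcal F$ stays in a compact convex set on which $\mathcal F$ is concave and uniformly elliptic. Second, $\mathcal T$ is linear, with $\mathcal T(P)\ge0$ and $\|\mathcal T(P)\|$ comparable to $\|P\|$ for $P\ge0$. Both hold here. Schauder estimates then bound all derivatives of $\varphi$, so the set of $t$ is closed. \qed

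\section{Examples}

\begin{example}\label{extwist}
Let $M$ be a torus twist. The Nijenhuis tensor of $I$ vanishes whenever one argument is vertical, and on horizontal vectors it vanishes by \eqref{nij}. The same holds for $J$ and $K$, so $M$ is hypercomplex.

Let $\sigma$ be the real $(2,0)$-form lifted from $S$, and let $\tau=a'\wedge a''$, where $a$ is a component of the connection form. The forms $da'$ and $da''$ are basic and have no $(0,2)$-part, so their products with $\sigma$ vanish. Hence $\sigma\wedge\tau$ is a real, positive, holomorphic $(4,0)$-form, and $M$ is an $SL(2,\HH)$-manifold \cite{V1}.

Nilmanifolds are $SL(2,\HH)$-manifolds by \cite{BDV}. The property passes to free finite quotients, because the holonomy acts on $\Lambda^{4,0}$ through the torsion-free group $\R_{>0}$. This proves the ``if'' part of Theorem \ref{main}.

The computations of Subsection \ref{subparity} apply to any torus twist. If $v=0$, then $\sigma+\tau$ is a balanced HKT metric. If $v\neq0$, then $\sigma$ is $\pa$-exact, there is no HKT metric, and $h^{0,1}$ is odd. The $T^4$-bundles over K3 surfaces discussed in \cite{GLV} are torus twists.
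\end{example}

\begin{example}
The hypotheses of Theorem \ref{parity} cannot be dropped. The Hopf manifold $(\HH^2\setminus0)/(q\sim2q)$ is HKT and has $h^{0,1}=1$; its holonomy is not contained in $SL(2,\HH)$. The product of two torus twists with $v\ne0$ is an $SL(4,\HH)$-manifold with even $h^{0,1}$. It has no HKT metric, since one would restrict to an HKT metric on each factor.

We do not know whether $SL(n,\HH)$ can be the holonomy group of a compact hypercomplex manifold for $n\ge3$.
\end{example}

\end{document}
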